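\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\def\vol{\mathop{\rm vol}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}
\title{Mixed volumes and the curvature of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We shall show that the dimension and volume of a compact irreducible
hyperk\"ahler manifold $M^{4k}$ determine the ${\cal L}^2$ norm of its
curvature up to an absolute factor:
\begin{equation}
\frac35\;<\;\frac{\Vert R\Vert}{\sqrt{192\pi^2k}\;(\vol M)^{(k-1)/2k}}\;\le\;1.
\label{main}
\end{equation}
The middle term is topological, by the formula of Hitchin and Sawon \cite{HS}:
\begin{equation}
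\Vert R\Vert^{2k}=(192\pi^2k)^k\,(\vol M)^{k-1}\sqrt{\hat A}\,[M].
\label{HS}
\end{equation}
The upper bound in (\ref{main}) is Jiang's theorem that
$\sqrt{\hat A}\,[M]\le1$ \cite{Ji}, and what is new is the lower bound. The
general information previously available from below was the positivity of
$\sqrt{\hat A}\,[M]$, which on clearing denominators gives a constant that
deteriorates with $k$. For both known infinite series of examples the middle
term tends to $\sqrt e/2=0.824\ldots$.

The estimate comes from a property of the Rozansky--Witten invariants \cite{RW}
which is our main theorem: they are mixed volumes. To any $k$ positive
semidefinite tensors $A_1,\dots,A_k\in Sym^2\,\mathfrak{sp}(k)$ we attach a
linear combination $V(A_1,\dots,A_k)$ of these invariants, and such combinations
span the invariants of all bridgeless graphs. Each of them is non-negative, and
they satisfy the Alexandrov--Fenchel inequality
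\begin{equation}
V(A_1,A_2,A_3,\dots,A_k)^2\ge V(A_1,A_1,A_3,\dots,A_k)\,V(A_2,A_2,A_3,\dots,A_k).
\label{AFintro}
\end{equation}
The same holds for any hyperholomorphic connection on $M$. One consequence is a
non-abelian version of Fujiki's relation \cite{Fu}, in which the equality becomes
an inequality. Another is that the Segre numbers of $M$, suitably normalized,
form a log-concave sequence. To reach (\ref{main}) we write the $\hat A$-genus,
whose value is $k+1$, as an average of the volumes $V(A,\dots,A)$.

The tools have been used before in other settings. Deducing a global
Alexandrov--Fenchel inequality from a pointwise one by solving a linear equation
is the method of Gromov \cite{Gr} and Dinh and Nguy\^en \cite{DN} for K\"ahler
classes. Treating $(2,0)$-forms as the quaternionic counterpart of $(1,1)$-forms
is due to Verbitsky and Alesker \cite{Ve2,AV}. The representation of $\hat A$ as
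an expectation is L\'evy's area formula \cite{Le}, familiar in index theory from
Bismut \cite{Bi}. The point here is that the argument can be carried out on the
holonomy bundle of $M$. There the individual components of the curvature are
globally defined forms, and irreducibility takes the place of ellipticity. The
closest earlier inequalities, those of Jiang \cite{Ji}, Beckmann and Song
\cite{BS} and Sawon \cite{Sa2}, use the Hodge--Riemann relations on $M$ itself.

These results fall short of the central problem of the subject, the finiteness of
the number of deformation types in each dimension. This is now known for
$b_2\ge5$ \cite{EM}, where Lagrangian fibrations are available and also give
sharp bounds on $b_2$ \cite{FWZ}. Our inequalities hold for every $b_2$, but they
do not settle the remaining cases, and the constant $3/5$ is not optimal.

\section{Quaternionic determinants}

We begin with the linear algebra of a tangent space $T=\HH^k$. It has a metric
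$g$, complex structures $I,J,K=IJ$, K\"ahler forms $\omega_1=g(I\cdot,\cdot)$,
$\omega_2=g(J\cdot,\cdot)$, $\omega_3=g(K\cdot,\cdot)$, and a volume form $dv$.
Types of forms always refer to $I$, so that $\omega=\omega_2+i\omega_3$ has type
$(2,0)$.

Call a real bilinear form {\it invariant} if it is preserved by $I,J,K$, and
{\it Hermitian} if it is invariant and symmetric. To a Hermitian form $h$
corresponds the $(2,0)$-form
$$\omega_h=h(J\cdot,\cdot)+i\,h(K\cdot,\cdot).$$
We can split $T$ orthogonally into quaternionic lines on which $h=\lambda_jg$,
and then $\omega_h^k=\lambda_1\cdots\lambda_k\,\omega^k$. The product
$\det h=\lambda_1\cdots\lambda_k$ is the Moore determinant. Its polarization is
the mixed discriminant $D$, given by
$$\omega_{h_1}\wedge\dots\wedge\omega_{h_k}=D(h_1,\dots,h_k)\,\omega^k .$$
In particular $D(h,g,\dots,g)=\tr h/4k$, where the trace is the real one.

Two Hermitian forms, one of them positive definite, can be diagonalized
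simultaneously. So $\det$ is a hyperbolic polynomial whose cone consists of the
positive definite forms, and G\aa rding's theory \cite{Ga} gives the following
(see also \cite{Al}).

\begin{prp}\label{point}
If $h_1,\dots,h_k$ are positive semidefinite then $D(h_1,\dots,h_k)\ge0$. If
$h_2,\dots,h_k$ are positive definite and $h$ is any Hermitian form, then
$$D(h,h_2,h_3,\dots,h_k)^2\ge D(h,h,h_3,\dots,h_k)\,D(h_2,h_2,h_3,\dots,h_k).$$
\end{prp}

By the first statement $D$ is monotone in each semidefinite argument. Comparing
$h_2,\dots,h_k$ with a small multiple of $g$, we see that $D(h_1,\dots,h_k)>0$
when these are definite and $h_1$ is semidefinite and non-zero.

\vskip .25cm
We need two ways of producing Hermitian forms. The first starts from an arbitrary
real bilinear form $B$. Write $B^t$ for its transpose and
$B^I=B(I\cdot,I\cdot)$, and similarly $B^J$ and $B^K$. Let $[B]$ be the symmetric
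part of $(B+B^I+B^J+B^K)/4$, which is Hermitian. Define a $(2,0)$-form by
$$\alpha_B(X,Y)=B(Y,JX)-B(X,JY),\qquad X,Y\in T^{1,0}.$$
On $T^{1,0}$ we have $K=-iJ$, so that $\alpha_h=\omega_h$ for Hermitian $h$. The
map $\rho(\alpha)=\overline{J^*\alpha}$ is an antilinear automorphism of the
algebra of $(p,0)$-forms, and substituting in the definition gives
$$\alpha_{B^I}=\alpha_B,\qquad \alpha_{B^J}=\alpha_{B^t}=\rho(\alpha_B).$$
Thus for symmetric $B$ the form $\alpha_B$ equals $\omega_{[B]}$ and is fixed by
$\rho$. For skew $B$ it changes sign under $\rho$, and it vanishes if $B$ is also
invariant. It follows that for every $B$
\begin{equation}
{\rm Re}\,\frac{\alpha_B\wedge\omega_{h_2}\wedge\dots\wedge\omega_{h_k}}{\omega^k}
=D([B],h_2,\dots,h_k),
\label{real}
\end{equation}
and that
\begin{equation}
\alpha_B=\omega_{[B]}\quad\mbox{if $B-B^t$ is invariant.}
\label{hess}
\end{equation}

The second starts from a real invariant 2-form $\eta$, which is the same as an
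element of $\mathfrak{sp}(k)$. Put
$$h_\eta(X,Y)=g(\iota_X\eta,\iota_Y\eta).$$
Conjugating $\eta$ into the maximal torus, we find an orthonormal coframe
$e_j^0,e_j^1,e_j^2,e_j^3$ for each of $k$ orthogonal quaternionic lines, such that
$$\omega_1=\sum_j(e_j^0\wedge e_j^1+e_j^2\wedge e_j^3),\qquad
\eta=\sum_j\mu_j(e_j^0\wedge e_j^1-e_j^2\wedge e_j^3).$$
Then $h_\eta$ is Hermitian with eigenvalues $\mu_j^2$, and for $s,t\in\C$
\begin{equation}
\frac{(s\omega_1+t\eta)^{2k}}{(2k)!}=\prod_j(s^2-t^2\mu_j^2)\,dv
=\det(s^2g-t^2h_\eta)\,dv .
\label{pf}
\end{equation}
On the $j$-th line, with volume form $dv_j$, we have $\eta\wedge\bar\omega=0$,
$\eta^2=-2\mu_j^2\,dv_j$ and $\omega\wedge\bar\omega=4\,dv_j$. Expanding the
powers of $\bar\omega$ over the lines therefore gives
\begin{equation}
\omega_{h_\eta}\wedge\bar\omega^k=-2k\,\eta^2\wedge\bar\omega^{k-1}.
\label{square}
\end{equation}

\section{The holonomy bundle}

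Now let $M^{4k}$ be a compact connected hyperk\"ahler manifold, and let
$\pi:P\to M$ be a principal bundle for a compact Lie group $G$. We fix a
connection with two properties:
\begin{itemize}
\item its curvature $F$ is invariant under $I,J,K$, which means that the
connection is hyperholomorphic in the sense of \cite{Ve1};
\item its holonomy group is the whole of $G$.
\end{itemize}
The main example is the Levi-Civita connection on the $Sp(k)$ frame bundle of $M$.
The first property then follows from the symmetry $R_{ijlm}=R_{lmij}$, and the
second is the definition of irreducibility.

A {\it horizontal form} is a section over $P$ of $\pi^*\Lambda T^*M$. We impose no
equivariance. For a function $f$ on $P$, let $d_Hf$ be the restriction of $df$ to
horizontal vectors. For $a$ a form on $M$ put
$$d_H(fa)=d_Hf\wedge a+f\,da,\qquad \nabla(fa)=d_Hf\otimes a+f\,\nabla a,$$
using the Levi-Civita connection. Then $d_H$ is a derivation, it is the
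skew-symmetrization of $\nabla$, and it splits by type as
$\partial+\bar\partial$. It commutes with averaging over $G$, which turns
horizontal forms into forms on $M$. So Stokes' theorem holds for $d_H$, provided
we integrate with Haar measure along the fibres.

The square of $d_H$ is not zero. If $X_a$ are the vertical vector fields of a
basis of the Lie algebra $\g$, and $F^a$ the components of the curvature, then
\begin{equation}
d_H^2f=-\sum_a(X_af)\,F^a .
\label{dd}
\end{equation}
The right hand side is invariant, and in particular of type $(1,1)$. Hence
$d_H^2$ raises the type of every horizontal form by $(1,1)$, and we still have
$\partial^2=0$. This is all that will be needed.

From now on a Hermitian form is a smooth field $h$ of such forms on $\pi^*TM$,
and we call it {\it closed} if $\partial\omega_h=0$. The metric $g$ is closed. For
a fixed $\xi\in\g^*$, the component $\eta_\xi=\langle F,\xi\rangle$ is an
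invariant horizontal 2-form, and $d_H\eta_\xi=0$ by the Bianchi identity. Write
$h_\xi=h_{\eta_\xi}$. Applying $d_H$ to (\ref{square}) gives
$\partial\omega_{h_\xi}\wedge\bar\omega^k=0$, so $h_\xi$ is closed and positive
semidefinite. It is quadratic in $\xi$, so it extends to a linear map
$A\mapsto h_A$ from $Sym^2\g^*$ to closed Hermitian forms, with
$h_{\xi\otimes\xi}=h_\xi$. This map preserves semidefiniteness.

Let $dm$ be the product of Riemannian and Haar measure on $P$, scaled to have
total mass one. We define the {\it mixed volume} of $k$ Hermitian forms by
$$V(h_1,\dots,h_k)=\int_PD(h_1,\dots,h_k)\,dm .$$

\vskip .25cm
There is a rule for integration by parts. Given a real horizontal 1-form $a$, set
$\theta=-(a\circ J+i\,a\circ K)/2$. This has type $(1,0)$, with
$\theta(Y)=-a(JY)$ on $T^{1,0}$. Since $I,J,K$ are parallel,
$$\partial\theta=\alpha_{\nabla a}.$$
If $h_2,\dots,h_k$ are closed then, by type,
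$$\alpha_{\nabla a}\wedge\omega_{h_2}\wedge\dots\wedge\omega_{h_k}\wedge\bar\omega^k
=d_H(\theta\wedge\omega_{h_2}\wedge\dots\wedge\omega_{h_k}\wedge\bar\omega^k).$$
The form $\omega^k\wedge\bar\omega^k$ is a positive constant times $dv$. So
Stokes' theorem and (\ref{real}) give $V([\nabla a],h_2,\dots,h_k)=0$. In the
special case $a=d_Hf$, the skew part of $\nabla a$ is invariant by (\ref{dd}).
Then (\ref{hess}) shows that $\omega_{[\nabla a]}=\partial\theta$, which is
$\partial$-closed. We have proved

\begin{prp}\label{parts}
If $h_2,\dots,h_k$ are closed, then $V([\nabla a],h_2,\dots,h_k)=0$ for every real
horizontal $1$-form $a$. For every real function $f$ on $P$, the form
$[\nabla d_Hf]$ is closed.
\end{prp}

\section{Mixed volumes}

Suppose that $k\ge2$ and that $h_2,\dots,h_k$ are closed and positive definite.
Consider the operator on real functions on $P$
$$Lf=D([\nabla d_Hf],h_2,\dots,h_k).$$
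By the observation after Proposition \ref{point}, the expression
$Q(a,b)=D([a\otimes b],h_2,\dots,h_k)$ is a positive definite inner product on
horizontal 1-forms. Taking $a=u\,d_Hf$ in Proposition \ref{parts} we find
\begin{equation}
\int_Pu\,Lf\,dm=-\int_PQ(d_Hu,d_Hf)\,dm,
\label{green}
\end{equation}
so that $L=-d_H^*d_H$ for this inner product. The operator involves only
horizontal derivatives and is not elliptic. We claim that nevertheless
$L(C^\infty(P))$ is ${\cal L}^2$-dense in the functions of mean zero.

Chernoff's theorem \cite{Ch} says that every power of a symmetric first order
differential operator on a Hermitian bundle over a closed manifold is essentially
self-adjoint on smooth sections, whether or not the operator is elliptic. Apply it
to $(f,a)\mapsto(d_H^*a,d_Hf)$. The square of this operator is diagonal with $-L$
as one entry, so $L$ is essentially self-adjoint. If $u\in{\cal L}^2(P)$ is
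orthogonal to $L(C^\infty(P))$, there are therefore smooth $u_n\to u$ with
$Lu_n\to0$. By (\ref{green}) we have $d_Hu_n\to0$, so $d_Hu=0$ as a distribution.

This is where the holonomy is used. For a vector $w$ in an irreducible
representation $W$ of $G$, the equivariant function
$$p\mapsto\int_Gu(p\gamma)\,\gamma w\,d\gamma$$
is a section of the bundle associated to $W$. It is weakly parallel, and hence
smooth and parallel. As the holonomy group is $G$, it vanishes unless $W$ is
trivial. By the Peter--Weyl theorem $u$ is a function on $M$, and so it is
constant. This proves the claim.

\vskip .25cm
Now let $h$ be a closed form with $V(h,h_2,\dots,h_k)=0$, so that the function
$\phi=D(h,h_2,\dots,h_k)$ has mean zero. Choose smooth $f_n$ with
$\phi+Lf_n\to0$ in ${\cal L}^2$, and put $h^{(n)}=h+[\nabla d_Hf_n]$. Using first
Proposition \ref{parts} and then Proposition \ref{point},
$$V(h,h,h_3,\dots,h_k)=V(h^{(n)},h^{(n)},h_3,\dots,h_k)
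\le\int_P\frac{(\phi+Lf_n)^2}{D(h_2,h_2,h_3,\dots,h_k)}\,dm .$$
The denominator is a fixed positive function on a compact manifold, so in the
limit
$$V(h,h,h_3,\dots,h_k)\le0 .$$
Given any closed $h_1$, we apply this to $h=h_1-ch_2$, where
$$c=V(h_1,h_2,h_3,\dots,h_k)/V(h_2,h_2,h_3,\dots,h_k).$$
To pass to semidefinite forms, replace $h_j$ by $h_j+\epsilon g$ and let
$\epsilon\to0$. The outcome is

\begin{thm}\label{AF}
Let $P$ be the holonomy bundle of a hyperholomorphic connection with compact
holonomy group, over a compact hyperk\"ahler manifold $M^{4k}$ with $k\ge2$. If
$h_1,\dots,h_k$ are closed Hermitian forms on $P$, and $h_2,\dots,h_k$ are
positive semidefinite, then
$$V(h_1,h_2,h_3,\dots,h_k)^2\ge V(h_1,h_1,h_3,\dots,h_k)\,V(h_2,h_2,h_3,\dots,h_k).$$
\end{thm}

For a closed semidefinite $h$, write $v_j(h)$ for the mixed volume of $j$ copies
of $h$ and $k-j$ copies of $g$. Then $v_0=1$, and the theorem gives
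\begin{equation}
v_j(h)^2\ge v_{j-1}(h)\,v_{j+1}(h),\qquad 0\le v_j(h)\le v_1(h)^j .
\label{logc}
\end{equation}
The second inequality follows from the first when $h$ is definite, since the
ratios $v_{j+1}/v_j$ then decrease, and in general by continuity. Summing over
$j$, we have for real $s$
\begin{equation}
\int_P\det(s^2g+h)\,dm\le\bigl(s^2+v_1(h)\bigr)^k,
\label{fujiki}
\end{equation}
which for $k=1$ is trivially an equality.

\begin{trivlist}\item[]{\bf Remarks}

\noindent 1. Take $h=h_\xi$. By (\ref{pf}), the second inequality in (\ref{logc})
then bounds the integral of $(-1)^k\eta_\xi^{2k}$ by the $2k$-th power of the
${\cal L}^2$ norm of $\eta_\xi$. When $G=U(1)$ and $M$ is irreducible, $\eta_\xi$
is a closed form on $M$, and Fujiki's relation \cite{Fu} says that equality holds.
So the constant cannot be improved.

\vskip .15cm
\noindent 2. For the frame bundle put $V(A_1,\dots,A_k)=V(h_{A_1},\dots,h_{A_k})$,
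so that Theorem \ref{AF} becomes (\ref{AFintro}). To recognize these numbers, view
the curvature as $\Phi\in\Omega^{0,1}(Sym^3T^*)$, as in \cite{HS}. A frame turns
$\xi$ into an element of $Sym^2T$, and $\eta_\xi$ is its contraction with two
indices of $\Phi$. By the conjugate of (\ref{square}), $\bar\omega_{h_A}$ is a
constant times the $(0,2)$-form obtained from $\Phi\wedge\Phi$ by joining one
index of each factor with $\omega^{-1}$ and contracting the other four with $A$.

Integration over the fibre replaces $A_1\otimes\dots\otimes A_k$ by its
$Sp(k)$-average. By Weyl's first fundamental theorem, this is a linear combination
of pairings of the $4k$ free indices. Each pairing completes the $k$ given edges to
a trivalent graph, and graphs with a loop contribute zero because $\Phi$ is
symmetric. Hence $\vol M\cdot V(A_1,\dots,A_k)$ is a linear combination of
Rozansky--Witten invariants, with coefficients independent of $M$. Conversely, the
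semidefinite tensors span $Sym^2\g^*$, so every graph with a perfect matching lies
in the span of the mixed volumes. By Petersen's theorem this includes all
bridgeless graphs.
\end{trivlist}

\section{Segre numbers}

The simplest characteristic classes to which Theorem \ref{AF} applies are the
Segre classes $\sigma(E)=c(E)^{-1}$. Let $E$ be a Hermitian vector bundle of rank
$r$ with a hyperholomorphic connection, whose holonomy group $G\subset U(r)$ is
compact and transitive on the unit sphere $S\subset\C^r$. The tangent bundle of an
irreducible $M$ is an example, with $r=2k$.

For a Hermitian matrix $H$, the term of degree $2j$ in $\det_\C(1+H)^{-1}$ is the
trace of $H$ on $Sym^{2j}\C^r$. By Schur's lemma this is $\binom{r+2j-1}{2j}$ times
the average of $\langle Hv,v\rangle^{2j}$ over $v\in S$. Fix a unit vector $v$, and
consider on the holonomy bundle the form
$$\eta=\frac{i}{2\pi}\langle Fv,v\rangle,$$
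which is one of the $\eta_\xi$. By transitivity, the Chern--Weil form of
$\sigma_{2j}(E)$ is $\binom{r+2j-1}{2j}$ times the average of $\eta^{2j}$ over $G$.
Taking the coefficient of $s^{2k-2j}t^{2j}$ in (\ref{pf}), we get
$$(-1)^j\int_M\sigma_{2j}(E)\,\omega_1^{2k-2j}
=\frac{(r+2j-1)!}{(r-1)!}\,(2k-2j)!\binom kj\,v_j(h_\eta)\vol M .$$
Together with (\ref{logc}) this gives

\begin{thm}\label{segre}
For such a bundle $E$, and in particular for the tangent bundle of a compact
irreducible hyperk\"ahler manifold, the numbers
$$a_j=\frac{(-1)^j\,j!\,(k-j)!}{(r+2j-1)!\,(2k-2j)!}\int_M\sigma_{2j}(E)\,\omega_1^{2k-2j},
\qquad 0\le j\le k,$$
are non-negative and satisfy $a_j^2\ge a_{j-1}a_{j+1}$.
\end{thm}

For the tangent bundle of the Hilbert square of a K3 surface, with $\omega_1$ of
Beauville--Bogomolov square one, the sequence is $1/24,\ 1/8,\ 1/5$.

\section{The $\hat A$-genus}

From here on $M$ is irreducible and $P$ is its frame bundle. The Lie algebra
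$\g=\mathfrak{sp}(k)$ has dimension $N=k(2k+1)$ and acts on $\R^{4k}$. We identify
it with its dual by the inner product $\tr(\zeta^t\zeta')$.

The norm in (\ref{HS}) is $\Vert R\Vert^2=\frac14\int_M\sum R_{ijlm}^2\,dv$, and
the sum of $\tr h_\xi$ over an orthonormal basis of $\g$ is $\sum R_{ijlm}^2$. Now
$v_1(h_\xi)$ is an invariant quadratic form on a simple Lie algebra, and so a
multiple of $|\xi|^2$. Summing over the basis determines the multiple:
\begin{equation}
v_1(h_\xi)=\frac{|\xi|^2}{N}\,\frac{\Vert R\Vert^2}{k\vol M}.
\label{v1}
\end{equation}

We shall choose $\xi$ at random. Let $u_1,w_1,u_2,w_2,\dots$ be independent
standard Gaussian vectors in $\R^{4k}$, and define $\xi\in\g$ by
$$\langle\xi,\zeta\rangle=\sum_{m=1}^\infty\frac{\langle\zeta u_m,w_m\rangle}{2\pi m}
\qquad(\zeta\in\g).$$
The series converges in mean square. Conditionally on the $u_m$, the vector $\xi$
is a centred Gaussian whose covariance is the quadratic form
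\begin{equation}
C(\zeta)=\sum_{m=1}^\infty\frac{|\zeta u_m|^2}{4\pi^2m^2}.
\label{cov}
\end{equation}
If $\zeta$ has eigenvalues $\pm i\theta_1,\dots,\pm i\theta_k$ on $\C^{2k}$, then
each $\theta_j^2$ occurs four times as an eigenvalue of $\zeta^t\zeta$ on
$\R^{4k}$. Writing $\E$ for expectation, we obtain L\'evy's formula
$$\E\,e^{i\langle\xi,\zeta\rangle}=\E\,e^{-C(\zeta)/2}
=\prod_{j,m}\Bigl(1+\frac{\theta_j^2}{4\pi^2m^2}\Bigr)^{-2}
=\prod_{j=1}^k\Bigl(\frac{\theta_j/2}{\sinh\theta_j/2}\Bigr)^2 .$$
The right hand side is the invariant function which, evaluated on $F/2\pi$, gives
the Chern--Weil form of $\hat A(M)$. All moments of $\xi$ are finite, by
(\ref{mink}) below, so we may compare Taylor coefficients. This shows that the
$\hat A$-form, pulled back to $P$, is $\E\exp(i\eta_\xi/2\pi)$. From (\ref{pf}) it
follows that for real $s$
\begin{equation}
\int_Me^{s\omega_1}\hat A(M)=\vol M\cdot\E\int_P\det\Bigl(s^2g+\frac{h_\xi}{4\pi^2}\Bigr)dm .
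\label{levy}
\end{equation}
We apply (\ref{fujiki}) for each value of $\xi$, and substitute (\ref{v1}) and
(\ref{HS}). With $Y=48|\xi|^2/N$ the result is
\begin{equation}
\int_Me^{s\omega_1}\hat A(M)\le
\E\Bigl(s^2(\vol M)^{1/k}+Y\bigl(\sqrt{\hat A}\,[M]\bigr)^{1/k}\Bigr)^k .
\label{rr}
\end{equation}
The random variable $Y$ depends only on $k$, and it remains to estimate its $k$-th
moment.

\vskip .25cm
Let $z$ be a standard Gaussian element of $\g$, independent of the $u_m$.
Conditionally on the $u_m$, the variables $|\xi|^2$ and $C(z)$ have the same
distribution. Since $Sp(k)$ is transitive on unit vectors $v$, the distribution of
$T=8|zv|^2$ does not depend on $v$. Put $U=\sum_m|u_m|^2/m^2$. Minkowski's
inequality in the variable $z$, applied to the sum (\ref{cov}), gives for every
$p\ge1$
\begin{equation}
\E\,|\xi|^{2p}\le(32\pi^2)^{-p}\;\E\,U^p\;\E\,T^p .
\label{mink}
\end{equation}

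To find the distribution of $T$, write $z$ as a skew-Hermitian quaternionic matrix
and take $v$ to be the first basis vector. Then
$$|z|^2=4\sum_i|z_{ii}|^2+8\sum_{i<j}|z_{ij}|^2,\qquad
|zv|^2=|z_{11}|^2+\sum_{j>1}|z_{1j}|^2 .$$
So $T=2\chi^2_3+\chi^2_{4k-4}$, with independent chi-squared variables. We have
$\E\exp(t\chi^2_d)=(1-2t)^{-d/2}$, and hence, using Wallis's product,
$$\E\,e^{U/8}=\prod_m\Bigl(1-\frac1{4m^2}\Bigr)^{-2k}=\Bigl(\frac\pi2\Bigr)^{2k},
\qquad
\E\,e^{T/6}=\frac4{\sqrt3}\Bigl(\frac94\Bigr)^k .$$
The inequality $x^k\le(k/et)^ke^{tx}$, valid for $x\ge0$ and $t>0$, converts these
into
$$\E\,U^k\le\Bigl(\frac{2\pi^2k}{e}\Bigr)^k,\qquad
\E\,T^k\le\frac4{\sqrt3}\Bigl(\frac{27k}{2e}\Bigr)^k .$$
Substituting in (\ref{mink}), and noting that $(1+1/2k)^k\ge3/2$, we get
\begin{equation}
\E\,Y^k\le\frac4{\sqrt3}\Bigl(\frac{2k}{2k+1}\Bigr)^k\Bigl(\frac9{2e}\Bigr)^{2k}
<2\Bigl(\frac9{2e}\Bigr)^{2k}.
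\label{moment}
\end{equation}
Now set $s=0$ in (\ref{rr}). The left hand side is
$\hat A[M]=\chi(M,{\cal O})=k+1$, and we arrive at

\begin{thm}\label{gap}
Every compact irreducible hyperk\"ahler manifold $M^{4k}$ satisfies
$$\sqrt{\hat A}\,[M]>\frac{k+1}{2}\Bigl(\frac{2e}{9}\Bigr)^{2k}.$$
\end{thm}

Since $2e/9>3/5$, this and (\ref{HS}) give the lower bound in (\ref{main}). Jiang
\cite{Ji} proved that $\sqrt{\hat A}\,[M]<1$ for $k\ge2$, and the K3 surface has
$\sqrt{\hat A}\,[M]=1$, which gives the upper bound.

\section{Line bundles and examples}

The case $s=1$ of (\ref{rr}) has an algebraic meaning. Let ${\cal N}$ be an ample
line bundle on $M$, and take the hyperk\"ahler metric with
$[\omega_1]=c_1({\cal N})$. Its volume is $d=c_1({\cal N})^{2k}/(2k)!$, and by
Kodaira vanishing the left hand side of (\ref{rr}) is $h^0(M,{\cal N})$. Formula
(\ref{levy}) shows that this is at least $d$, as was known from \cite{Ji}. In the
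other direction, Minkowski's inequality, (\ref{moment}) and Jiang's bound give
$h^0(M,{\cal N})^{1/k}<d^{1/k}+2^{1/k}(9/2e)^2$. For $k\ge2$ the last term is less
than $4$, and for a K3 surface $h^0=d+2$. So in every dimension
$$0\le h^0(M,{\cal N})^{1/k}-\Bigl(\frac{c_1({\cal N})^{2k}}{(2k)!}\Bigr)^{1/k}<4 .$$

\vskip .25cm
Finally we compare Theorem \ref{gap} with the examples. For the Hilbert scheme of
$k$ points on a K3 surface and for the generalized Kummer variety of the same
dimension, Sawon \cite{Sa1} found respectively
$$\sqrt{\hat A}\,[M]=\frac{(k+3)^k}{4^k\,k!},\qquad
\sqrt{\hat A}\,[M]=\frac{(k+1)^{k+1}}{4^k\,k!}.$$
In both cases the $k$-th root tends to $e/4=0.679\ldots$, whereas the theorem gives
$(2e/9)^2=0.364\ldots$. An exponential lower bound is therefore of the right form,
although the base is presumably too small. For $k=2$ the sharp bound is known: it
is $\sqrt{\hat A}\,[M]\ge25/32$, which is equivalent to Beauville's inequality
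$\chi(M)\le324$ quoted in \cite{HS}, and the Hilbert scheme attains it. We do not
know whether the Hilbert scheme has the least curvature in every dimension.

\end{document}
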